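\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\dbslash}{/\!\!/}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Endom}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}
\title[Singularities of Marsden-Weinstein reductions]{Singularities of Marsden-Weinstein reductions for quivers in arbitrary characteristic}
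\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every characteristic, the Marsden-Weinstein reductions for a quiver are normal and Gorenstein, with symplectic (so canonical and pseudo-rational) singularities. We also find their defining equations. There are consequences for integral models and for sums of conjugacy classes.
\end{abstract}
\maketitle

\section{Introduction}
In this paper $K$ is an algebraically closed field of arbitrary characteristic $\ell\ge 0$. The closure of a conjugacy class of matrices over $K$ is normal and Cohen-Macaulay, with rational singularities. For $\ell=0$ this is due to Kraft and Procesi \cite{KP}. For $\ell>0$, Donkin \cite{Dconj} obtained normality by means of good filtrations, and Mehta and van der Kallen \cite{MK} obtained the rest by Frobenius splitting. These closures belong to a large family of varieties attached to quivers, whose normality for $\ell=0$ is a theorem of Crawley-Boevey \cite{CBno}. Our aim is to establish the finer properties for the whole family and for all $\ell$.

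Fix a quiver $Q$ with vertex set $I$, and write its arrows as $a:t(a)\to h(a)$. Its double $\overline Q$ has an additional arrow $a^*:h(a)\to t(a)$ for each $a\in Q$. For $\alpha\in\N^I$, the group $\GL(\alpha)=\prod_i\GL(\alpha_i,K)$ acts on
\[
\Rep(\overline Q,\alpha)=\bigoplus_{a\in\overline Q}\Mat(\alpha_{h(a)}\times\alpha_{t(a)},K),
\]
with a moment map $\mu_\alpha$ taking values in $\Endom(\alpha)=\prod_i\Mat(\alpha_i,K)$, namely
\[
\mu_\alpha(x)_i=\sum_{a\in Q,\ h(a)=i}x_ax_{a^*}-\sum_{a\in Q,\ t(a)=i}x_{a^*}x_a .
\]
Regard $\lambda\in K^I$ as a tuple of scalar matrices. The \emph{Marsden-Weinstein reduction} is
\[
N_Q(\lambda,\alpha)=\mu_\alpha^{-1}(\lambda)_{\mathrm{red}}\dbslash\GL(\alpha).
\]
We allow varieties to be empty or reducible.

Say that a normal variety $N$ has \emph{symplectic singularities} if its smooth locus carries a closed non-degenerate 2-form whose pullback is regular on every smooth variety which maps birationally to $N$. The map is not required to be proper, so no resolution is needed; for $\ell=0$ this is Beauville's notion. Our main theorem is the following.

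\begin{theorem}\label{t:main}
In every characteristic, and for all $Q$, $\lambda$ and $\alpha$, the variety $N_Q(\lambda,\alpha)$ is normal and Gorenstein (in particular Cohen-Macaulay), and it has symplectic singularities. Consequently its singularities are canonical and pseudo-rational. The same holds for the GIT quotient of $\mu_\alpha^{-1}(\lambda)_{\mathrm{red}}$ with respect to any character of $\GL(\alpha)$.
\end{theorem}

The proof also gives the equations of the variety. Write $\sigma_k(M)=\tr\wedge^kM$ for a square matrix $M$. By Donkin's theorem \cite{Dquiv}, the ring of invariants of the representation space of any quiver is generated by the functions $\sigma_k(w)$, where $k\ge1$ and $w$ is the product of the matrices along an oriented cycle. Let $J$ be the ideal in $K[\Rep(\overline Q,\alpha)]^{\GL(\alpha)}$ generated by the $\sigma_k(w)$, where now $w$ is a cyclically composable product of matrices $x_a$ and $\mu_\alpha(x)_i-\lambda_i1$, with at least one factor of the second kind.

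\begin{theorem}\label{t:eq}
The restriction map $K[\Rep(\overline Q,\alpha)]^{\GL(\alpha)}\to K[N_Q(\lambda,\alpha)]$ is surjective, with kernel $J$.
\end{theorem}

\begin{corollary}\label{c:Z}
For $\lambda=0$ these equations define a flat scheme over $\Z$ whose geometric fibres are the varieties $N_Q(0,\alpha)$. In particular the Hilbert series of $K[N_Q(0,\alpha)]$ does not depend on $K$.
\end{corollary}

\begin{corollary}\label{c:conj}
Given conjugacy classes $C_1,\dots,C_k$ in $\Mat(n,K)$, the variety
\[
\{(M_j)\in\overline{C_1}\times\dots\times\overline{C_k}\mid M_1+\dots+M_k=0\}\dbslash\GL(n,K)
\]
is normal and Gorenstein, with symplectic singularities.
\end{corollary}

We recall what was known. In characteristic zero, Bellamy and Schedler \cite{BS} strengthened Crawley-Boevey's theorem by showing that the singularities are symplectic. In that setting the Cohen-Macaulay property follows from vanishing theorems which are not available when $\ell>0$. For $\ell=0$, Theorem~\ref{t:eq} says that the quotient of the scheme-theoretic fibre is reduced, as expected in \cite{BS}. Cases of this are due to Crawley-Boevey \cite{CBmm}, Gan and Ginzburg \cite{GG}, Zhou \cite{Zhou} (flat moment maps), and Bertsch and Gammelgaard \cite{BG} (Dynkin quivers).

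In positive characteristic these varieties are usually studied by reduction modulo a sufficiently large prime, depending on $Q$ and $\alpha$; see for example \cite{BL}. One example understood for all $\ell$, besides conjugacy classes, is the quiver with one vertex and one loop, with $\lambda=0$. It gives the symmetric powers of the plane \cite{Vac}, and these are Cohen-Macaulay by a theorem of Blum-Smith and Marques \cite{BM}.

For $\ell>0$ one can also form the invariants of the scheme-theoretic fibre $\mu_\alpha^{-1}(\lambda)$. We show that they give $N_Q(\lambda,\alpha)$ when the fibre has the expected dimension. In the remaining cases we have not decided whether there can be additional, nilpotent, invariants; see Remark~\ref{r:fibre}.

\medskip
We use two results from \cite{CBmm}, both valid in any characteristic. Let $\epsilon_i$ be the coordinate vectors in $\Z^I$, and put
\[
(\alpha,\beta)=2\,\alpha\cdot\beta-\sum_{a\in\overline Q}\alpha_{t(a)}\beta_{h(a)},
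\qquad p(\alpha)=1-\tfrac12(\alpha,\alpha).
\]
Let $\Sigma_0$ consist of the positive roots $\alpha$ such that $p(\alpha)>\sum_tp(\beta^{(t)})$ for every expression $\alpha=\sum_t\beta^{(t)}$ as a sum of at least two positive roots.

(A) \cite[Theorem 1.2]{CBmm} There is a simple representation in $\mu_\alpha^{-1}(0)$ if and only if $\alpha\in\Sigma_0$, and then $\mu_\alpha^{-1}(0)$ has dimension $\alpha\cdot\alpha-1+2p(\alpha)$.

(B) \cite[Theorem 8.1]{CBmm} Suppose that $Q$ is connected, and that $\alpha_i>0$ and $(\alpha,\epsilon_i)\le0$ for all $i$. Then $\alpha\in\Sigma_0$, or some $\alpha_i$ equals 1, or $Q$ is extended Dynkin and $\alpha=m\delta$ with $m\ge2$. Here $\delta$ is the minimal positive imaginary root, and the one-loop quiver counts as extended Dynkin.

\medskip
The paper is arranged as follows. In Section~\ref{s:koszul} we identify the coordinate ring of the scheme defined by $J$ with the top hypercohomology of a Koszul complex. Section~\ref{s:form} introduces the 2-form. In Section~\ref{s:etale} we adapt the etale slices of \cite{CBno} to this scheme, and so reduce to $\lambda=0$. The main step is in Section~\ref{s:cyclic}. There, for suitable $\alpha$, we compute the cohomology of the structure sheaf and the dualizing sheaf of the moduli space of representations with a cyclic vector. Duality then gives the Gorenstein property, and restriction to curves gives the extension of the 2-form. Section~\ref{s:lower} shows how to lower a dimension vector, and Section~\ref{s:completion} assembles the proofs.

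\section{Koszul complexes and good filtrations}
\label{s:koszul}

From now on we write $X=\Rep(\overline Q,\alpha)$, $G=\GL(\alpha)$, $\g=\Endom(\alpha)$ and $\mu=\mu_\alpha$.

Call a rational module for a reductive group \emph{good} if it has a good filtration. Good modules have no higher cohomology, and they are preserved by tensor products and by restriction to Levi subgroups \cite[Chapter II.4]{Jan}. The exterior powers of the natural module for a general linear group, and of its dual, are good. By the Cauchy formula \cite[Theorem III.1.4]{ABW}, so is the coordinate ring of the representation space of any quiver.

To treat all GIT quotients together, let $U\subseteq X$ be the non-vanishing locus of a semi-invariant; the main case is $U=X$. Then $K[U]$ is an increasing union of twists of $K[X]$ by characters, so its tensor product with a good module has no higher cohomology. Define an ideal of $K[U]^G$ by
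\[
J_U=\{f(x,\mu(x)-\lambda)\mid f\in K[U\times\g]^G,\ f(x,0)=0\},
\]
and let $\cN\subseteq U\dbslash G$ be the corresponding closed subscheme. Donkin's theorem, applied to $\overline Q$ with a new loop at each vertex, shows that $J_X=J$. When $U=X$ we also denote $\cN$ by $\cN_Q(\lambda,\alpha)$.

Let $\cK$ be the Koszul complex of $\mu-\lambda:U\to\g$, with the term $K[U]\otimes\wedge^j\g^*$ in degree $-j$.

\begin{lemma}\label{l:koszul}
$\HH^k(G,\cK)=0$ for $k>0$, and the natural map $K[U]^G\to\HH^0(G,\cK)$ is surjective with kernel $J_U$.
\end{lemma}

\begin{proof}
Let $P\subseteq K[\g]$ be the ideal of the origin, and make $K[U]$ a $K[\g]$-module using $\mu-\lambda$. The normalized bar complex $B$ has $K[U]\otimes P^{\otimes j}$ in degree $-j$, and antisymmetrization gives an equivariant map of complexes $\cK\to B$.

Filter both complexes by the total degree in the factors other than $K[U]$. The associated graded map is obtained by tensoring $K[U]$ with the standard quasi-isomorphism from $\wedge\g^*$ to the bar complex computing $\operatorname{Tor}^{K[\g]}(K,K)$. Thus $\cK\to B_{\le d}$ is a quasi-isomorphism for all $d\ge\dim\g$. Now $B_{\le d}$ is a bounded complex of modules without higher cohomology, so $\HH^k(G,\cK)=H^k(B_{\le d}^G)$. Letting $d$ increase gives $\HH^k(G,\cK)=H^k(B^G)$. This vanishes for $k>0$, and for $k=0$ it is the cokernel of $(K[U]\otimes P)^G\to K[U]^G$.
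\end{proof}

The ideal $J_U$ vanishes on the scheme $U\cap\mu^{-1}(\lambda)$, and $\cK$ is exact away from this scheme. By localizing over $U\dbslash G$, it follows that the underlying set of $\cN$ is the (closed) image of $U\cap\mu^{-1}(\lambda)$.

Suppose now that $U=X$, $\alpha\neq0$ and $\lambda\cdot\alpha=0$. Then $\mu-\lambda$ takes values in the hyperplane $\g_0$ on which the sum of the traces vanishes. Let $\cK_0=K[X]\otimes\wedge\g_0^*$ be the resulting smaller Koszul complex.

\begin{lemma}\label{l:small}
$\HH^k(G,\cK_0)=0$ for $k>0$, and $\HH^0(G,\cK_0)=K[\cN]$.
\end{lemma}

\begin{proof}
Exterior multiplication by the trace gives an exact sequence $0\to\cK_0[1]\to\cK\to\cK_0\to0$, and hence exact sequences
\[
\HH^{k+1}(G,\cK_0)\to\HH^k(G,\cK)\to\HH^k(G,\cK_0)\to\HH^{k+2}(G,\cK_0).
\]
If $\lambda=0$, the complexes have an internal grading by $\N$, with $X^*$ in degree 1 and $\g^*$ in degree 2. The last map lowers this degree by 2, and for $k>0$ it is injective. The vanishing follows by induction on the degree. For general $\lambda$, the complex $\cK_0$ has an increasing filtration whose factors are the graded pieces of the complex for $\lambda=0$, so the vanishing persists. Finally take $k=0$ in the exact sequence.
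\end{proof}

\section{The symplectic form}
\label{s:form}

Consider on $X$ the forms
\[
\vartheta=\sum_{a\in Q}\tr(x_{a^*}\,dx_a),\qquad\omega=d\vartheta .
\]
A point $x$ of $X$ with values in a field $L\supseteq K$ gives elements $x^*\vartheta\in\Omega^1_{L/K}$ and $x^*\omega\in\Omega^2_{L/K}$. Conjugating $x$ by $g\in G(L)$ adds $\sum_i\tr(g_i^{-1}dg_i\,\mu(x)_i)$ to $x^*\vartheta$. Thus if $\mu(x)=\lambda$, then
\begin{equation}\label{e:gauge}
(g\cdot x)^*\vartheta=x^*\vartheta+\sum_i\lambda_i\,d\log\det g_i .
\end{equation}

\begin{lemma}\label{l:form}
If two $L$-points $x,x'$ of $\mu^{-1}(\lambda)$ give the same $L$-point of $X\dbslash G$, then $x^*\omega=x'^*\omega$.
\end{lemma}

\begin{proof}
By \eqref{e:gauge}, $x^*\omega$ is unchanged by conjugation. If $x$ is block triangular, only its diagonal blocks contribute to the traces. Thus $x^*\omega$ depends only on the composition factors of the $L\overline Q$-module given by $x$. By hypothesis $x$ and $x'$ have the same composition factors over the algebraic closure $\overline L$. Non-isomorphic finite-dimensional simple modules over $L$ have comaximal annihilators, so they have no common composition factor over $\overline L$. Hence $x$ and $x'$ have the same composition factors over $L$.
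\end{proof}

Suppose that $\cN$ is normal, and take a component with function field $F$. By a \emph{generic representation} for it we mean a lift of its generic point to a point $x$ of $U\cap\mu^{-1}(\lambda)$ with values in a finite separable extension of $F$. If one exists, then by the lemma and Galois descent $x^*\omega$ comes from a closed rational 2-form $\omega_\cN$ on the component, and this form does not depend on $x$.

We say that $\cN$ has \emph{property} (S) if the following conditions hold.

(1) $\cN$ is normal and Gorenstein.

(2) Each component has a generic representation.

(3) $\omega_\cN$ is regular and non-degenerate on the smooth locus, and its pullback is regular on every smooth irreducible variety which maps dominantly to a component of $\cN$.

\begin{lemma}\label{l:same}
If $\cN$ has property \textup{(S)}, then $K[\cN]=K[(U\cap\mu^{-1}(\lambda))_{\mathrm{red}}]^G$.
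\end{lemma}

\begin{proof}
Call the right hand side $R$. Since $\cN$ is reduced and is the image of $U\cap\mu^{-1}(\lambda)$, we have $K[\cN]\subseteq R$. If $\ell=0$, equality holds by linear reductivity. Otherwise each $f\in R$ has a power $f^{\ell^e}$ in $K[\cN]$, by \cite[Lemma A.1.2]{GIT}. As $R$ is reduced, evaluation at generic representations therefore embeds $R$ in a product of separable extensions of the function fields of the components. The image of $f$ is also purely inseparable over these fields, so $f$ is a rational function on $\cN$. It is integral over $K[\cN]$, so it is regular.
\end{proof}

\section{Etale local structure}
\label{s:etale}

The construction in this section is that of \cite[\S\S2--4]{CBno}, modified to keep track of $\cK$ and to avoid division by 2. For slices of quiver representations in positive characteristic see also \cite{DZ}.

We use Luna's Fundamental Lemma, which holds in all characteristics by Bardsley and Richardson \cite{BR}. Let $Y\to Y'$ be an equivariant morphism of smooth affine varieties with an action of a reductive group $\Gamma$. Suppose that it is etale at a point $y$ with closed orbit, and maps this orbit isomorphically onto a closed orbit. Then the image of $y$ has a neighbourhood $B$ in $Y\dbslash\Gamma$ which is etale over $Y'\dbslash\Gamma$, and whose inverse image in $Y$ is $Y'\times_{Y'\dbslash\Gamma}B$.

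\begin{proposition}\label{p:etale}
If $\cN_{Q'}(0,\kappa)$ has property \textup{(S)} for all $Q'$ and $\kappa$, then $\cN$ has property \textup{(S)} for all $Q$, $\lambda$, $\alpha$ and $U$.
\end{proposition}

\begin{proof}
View $\omega$ as an alternating bilinear form on the $\g$-$\g$-bimodule $X$. Under the trace pairing, $\mu(y)$ is the linear form $\xi\mapsto\omega(y,\xi y)$ on $\g$. A closed point of $\cN$ is the image of some $x\in\mu^{-1}(\lambda)$ whose orbit is closed in $U$, and we have
\begin{equation}\label{e:expand}
(\mu(x+c)-\lambda)(\xi)=\omega(c,[\xi,x])+\omega(c,\xi c).
\end{equation}
Since $\mu$ is constant on the orbit, $D=[\g,x]$ is isotropic.

By \cite{King}, $x$ is a direct sum of stable representations, say with dimension vectors $\beta^{(t)}$ and multiplicities $\kappa_t$. Its endomorphism algebra is $\h=\Endom(\kappa)$ and its stabilizer is $H=\GL(\kappa)$. As an $\h$-$\h$-bimodule,
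\[
X=\bigoplus_{s,t}\Mat(\kappa_s\times\kappa_t,K)\otimes X_{st}.
\]
The form $\omega$ is the product of the trace pairing and of perfect pairings between $X_{st}$ and $X_{ts}$. For $s=t$ the latter is the alternating form on $X_{tt}=\Rep(\overline Q,\beta^{(t)})$. Sub-bimodules correspond to families of subspaces of the $X_{st}$. By extending bases of the subspaces corresponding to $D$ to dual bases (for $s\ne t$) and symplectic bases (for $s=t$), we get a bimodule decomposition
\[
X=D\oplus D'\oplus W .
\]
Here $D'$ is isotropic and dual to $D$, and $W=(D\oplus D')^\perp$ is isomorphic, with its form, to $\Rep(\overline{Q'},\kappa)$ for some quiver $Q'$. Choose also a bimodule complement $\fl$ to $\h$ in $\g$, so that $\g^*=\h^*\oplus\fl^*$.

Let $C=\{c\in D'\oplus W\mid x+c\in U\}$. For $c\in C$, let $c_W$ be its component in $W$, and let $\nu(c)$ be the component of $\mu(x+c)-\lambda$ in $\fl^*$. Then \eqref{e:expand} gives
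\begin{equation}\label{e:slice}
\mu(x+c)-\lambda=(\mu_\kappa(c_W),\nu(c)),
\end{equation}
and shows that $d\nu_0$ kills $W$ and maps $D'$ isomorphically to $\fl^*$. Thus the Fundamental Lemma applies, at $c=0$, to both of the maps
\[
G\times^HC\to U,\quad(g,c)\mapsto g\cdot(x+c);
\qquad
C\to W\times\fl^*,\quad c\mapsto(c_W,\nu(c)).
\]
Take an affine neighbourhood $B\subseteq C\dbslash H$ which works for both, and replace $C$ by its inverse image.

Let $\cK_C$ be the Koszul complex on $C$ of the map \eqref{e:slice}, and put $\cN'=\cN_{Q'}(0,\kappa)$. Hypercohomology commutes with flat base change over the ring of invariants. Hence, by Lemma~\ref{l:koszul} and Shapiro's Lemma, the $K[B]$-module $\HH^0(H,\cK_C)$ is the coordinate ring of the inverse image of $\cN$ in $B$. The Koszul complex of $\mu_\kappa\times\mathrm{id}$ on $W\times\fl^*$ is quasi-isomorphic to that of $\mu_\kappa$ on $W$, so the same module is the coordinate ring of the inverse image of $\cN'\subseteq(W\times\fl^*)\dbslash H$. The two inverse images are therefore equal, and this scheme is etale over both $\cN$ and $\cN'$. This proves (1).

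Let $Z$ be the component of this scheme containing the image of 0. Take a generic representation $w$ for the corresponding component of $\cN'$, over a finite separable extension $L$ of the function field of $Z$. The point $(w,0)$ and the generic point of $Z$ together define $c\in C(L)$. By \eqref{e:slice}, $x+c$ is a generic representation for $\cN$, which proves (2). The restriction of $\omega$ to $D'\oplus W$ is pulled back from $W$, so $(x+c)^*\omega=w^*\omega$. Thus $\omega_\cN$ and $\omega_{\cN'}$ agree on $Z$. Condition (3) follows, since it is local in the etale topology.
\end{proof}

\begin{remark}\label{r:simple}
If $x$ is simple, then $H=K^*$ acts trivially on $C$, and $\cN'=W$ is a vector space of dimension $2p(\alpha)$. The construction thus shows that the simple locus in $\cN_Q(\lambda,\alpha)$ is smooth of dimension $2p(\alpha)$, and that over it $\mu^{-1}(\lambda)$ is a principal $G/K^*$-bundle.
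\end{remark}

\section{Representations with a cyclic vector}
\label{s:cyclic}

In this section $\cN=\cN_Q(0,\alpha)$, where $\alpha\neq0$ satisfies
\begin{equation}\label{e:neg}
(\beta,\gamma)<0\quad\text{whenever $\alpha=\beta+\gamma$ with $\beta,\gamma\in\N^I\setminus\{0\}$.}
\end{equation}
Choose a vertex $i$ with $n=\alpha_i>0$. Let $V=K^n$ be the space at this vertex, and let $Y=X\times V$. Let $Y_\beta$ be the variety of pairs $(x,v)$ for which the subrepresentation generated by $v$ has dimension vector $\beta$. The union of the $Y_\beta$ with $\sum_j\beta_j\ge k$ is open, and those with $\sum_j\beta_j=k$ are closed in it.

Suppose that $\beta\neq\alpha$ and that $Y_\beta$ is non-empty. Put $\gamma=\alpha-\beta$ and write $K^\alpha=K^\beta\oplus K^\gamma$. Let $P\subseteq G$ be the stabilizer of $K^\beta$, and let $\rho$ be the one-parameter subgroup with weight 0 on $K^\beta$ and weight $-1$ on $K^\gamma$. It decomposes $Y$ into weight spaces $Y^{-1}\oplus Y^0\oplus Y^1$. The set of pairs in which $v$ generates exactly $K^\beta$ has the form $S=S^0\times Y^1$, with $S^0$ open in $Y^0$. Taking the generated subspace defines a morphism $Y_\beta\to G/P$, so $Y_\beta\cong G\times^PS$. Thus $Y_\beta$ is smooth, of codimension
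\[
c_\beta=\dim Y^{-1}-\beta\cdot\gamma=\beta\cdot\gamma-(\beta,\gamma)+\gamma_i .
\]

We write $H_G^*$ for equivariant sheaf cohomology. The next lemma is the weight argument of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}; we include the proof because $G$ need not be linearly reductive. Van den Bergh \cite{VdB} used weight bounds of this kind to prove that modules of covariants are Cohen-Macaulay in characteristic zero.

\begin{lemma}\label{l:weights}
Let $E$ be a finite-dimensional $G$-module on which all weights of $\rho$ are less than $c_\beta$. Then the equivariant cohomology of $E\otimes\cO_Y$ with supports in $Y_\beta$ vanishes.
\end{lemma}

\begin{proof}
The only non-zero local cohomology sheaf is in degree $c_\beta$. It has an increasing filtration with factors
\[
\mathcal F=E\otimes\det\mathcal V\otimes(\operatorname{Sym}^m\mathcal V^*)^*\qquad(m\ge0),
\]
where $\mathcal V$ is the normal bundle of $Y_\beta$. So it is enough to show that $H^*_G(Y_\beta,\mathcal F)=H^*_P(S,\mathcal F|_S)$ is zero.

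At points of $S^0$ the fibres of $\mathcal V$ are quotients of $Y^{-1}$, so the fibres of $\mathcal F$ have negative weights. Cover $S$ by the products of $Y^1$ with affine open subsets of $S^0$. Their coordinate rings have weights $\le0$, so by the graded Nakayama Lemma the \v Cech complex of $\mathcal F|_S$ has negative weights. The same is then true of $H^*(S,\mathcal F|_S)$.

The coordinate ring of the unipotent radical $P_u$ also has weights $\le0$, so the Hochschild complex shows that $H^*(P_u,H^*(S,\mathcal F|_S))$ has negative weights. As $\rho$ is central in $P/P_u$, such a module has no $P/P_u$-cohomology. The Hochschild-Serre spectral sequences finish the proof.
\end{proof}

We use the same symbol for $\cK_0$ and for its pullback to $Y$.

\begin{lemma}\label{l:two}
For all $k$ there are isomorphisms of $K[X]^G$-modules
\[
\HH^k_G(Y_\alpha,\cK_0)\cong\HH^k(G,\cK_0)\cong\HH_G^{k+n-1}(Y_\alpha,\cK_0\otimes\det V^*).
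\]
\end{lemma}

\begin{proof}
The weights of $\rho$ on $\wedge\g_0^*$ are at most $\beta\cdot\gamma$. This is less than $c_\beta$, by \eqref{e:neg} if $\beta\ne0$, and because $\gamma_i=n$ if $\beta=0$. Thus the $Y_\beta$ with $\beta\neq\alpha$ can be removed one at a time without changing the hypercohomology, and
\[
\HH^k_G(Y_\alpha,\cK_0)=\HH^k(G,\cK_0\otimes K[V]).
\]
Only the part on which the scalars $K^*\subseteq G$ act trivially contributes, and this part is $\cK_0$.

The weight of $\rho$ on $\det V^*$ is $\gamma_i$. By \eqref{e:neg}, Lemma~\ref{l:weights} applies to the terms of $\cK_0\otimes\det V^*$ whenever $\beta\neq0$. So for the second isomorphism we may replace $Y_\alpha$ by $Y\setminus Y_0=X\times(V\setminus0)$. Now push forward to $X$. The part of $H^*(V\setminus0,\cO)\otimes\det V^*$ on which the scalars act trivially is the cohomology of $\cO(-n)\otimes\det V^*$, the canonical bundle of $\mathbb P(V)$. This is the trivial module, placed in degree $n-1$.
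\end{proof}

\begin{theorem}\label{t:basic}
Suppose that \eqref{e:neg} holds, and that $n=1$ or $\alpha\in\Sigma_0$. Then $\cN$ is irreducible of dimension $2p(\alpha)$, and it has property \textup{(S)}. Moreover $\HH^k(G,\cK_0)=0$ for $k\neq0$.
\end{theorem}

\begin{proof}
\emph{The Gorenstein property.}
Regard $v$ as an arrow from a new vertex of dimension 1. Then $Y_\alpha$ is both the stable and the semistable locus for a suitable character. It is a principal $G$-bundle over a smooth variety which is projective over $Y\dbslash G=X\dbslash G$; see \cite{King,ER}.

Let $Z$ be the scheme of zeros of $\mu:Y_\alpha\to\g_0$. It has codimension $\dim\g_0$. If $\alpha\in\Sigma_0$, this follows from (A). If $n=1$, a representation generated by $V$ has only scalar endomorphisms, so $\mu:Y_\alpha\to\g_0$ is even smooth. Thus $\cK_0$ resolves $\cO_Z$ on $Y_\alpha$, and $M=Z/G$ is a local complete intersection of pure dimension $2p(\alpha)+n-1$. The determinants of the $G$-modules $X$, $\g$ and $\g_0$ are trivial. By adjunction, the dualizing sheaf $\cD_M$ is therefore the line bundle associated to $\det V^*$.

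There is a projective morphism $\pi:M\to\cN$, and $H^k(M,\cO_M)=\HH^k(G,\cK_0)$ by Lemma~\ref{l:two}. The left hand side vanishes for $k<0$, and the right hand side for $k>0$. This gives the last assertion of the theorem, and Lemmas~\ref{l:small} and~\ref{l:two} now give
\[
R\pi_*\cO_M=\cO_\cN,\qquad R\pi_*\cD_M\cong\cO_\cN[1-n].
\]
By Grothendieck duality, the dualizing complex of $\cN$ is
\[
\cD^\bullet_\cN=R\mathcal{H}om(R\pi_*\cO_M,\cD^\bullet_\cN)
\cong R\pi_*\cD_M[2p(\alpha)+n-1]\cong\cO_\cN[2p(\alpha)].
\]
Thus $\cN$ is Gorenstein, of pure dimension $2p(\alpha)$. It is connected because it is a cone.

\emph{Normality.}
If $n=1$, then $M$ is smooth, so $\cN$ is normal. The two have the same dimension and $\pi_*\cO_M=\cO_\cN$, so $\pi$ is birational. Let $\cN^\circ$ be the largest open set over which it is an isomorphism.

If $n>1$, then $\alpha\in\Sigma_0$, and we let $\cN^\circ$ be the simple locus. By Remark~\ref{r:simple}, the direct sums of simple representations of dimension vectors $\beta^{(1)},\dots,\beta^{(r)}$ form a set of dimension at most $2\sum_tp(\beta^{(t)})$. For $r\ge2$ this is at most $2p(\alpha)-2$. So $\cN$ is normal by Serre's criterion.

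In both cases $\cN^\circ$ is smooth and its complement has codimension at least 2. Also there is an open subset $T\subseteq\mu^{-1}(0)$ which is a principal $G/K^*$-bundle over $\cN^\circ$, and each of whose points is generated by any non-zero vector in $V$. In particular there is a generic representation.

\emph{The 2-form.}
By \eqref{e:gauge} with $\lambda=0$, the form $\vartheta|_T$ descends to a 1-form $\vartheta_\cN$ on $\cN^\circ$, and $\omega_\cN=d\vartheta_\cN$. The tangent space of $\cN^\circ$ at the image of $x\in T$ is $[\g,x]^\perp/[\g,x]$, so $\omega_\cN$ is non-degenerate on $\cN^\circ$. By the codimension estimate, it is regular and non-degenerate on the whole smooth locus.

Let $f:Y'\to\cN$ be dominant, with $Y'$ smooth and irreducible. It suffices to prove that $f^*\vartheta_\cN$ is regular. Suppose that it has a pole of order $k\ge1$ along a prime divisor. At a general point $y$ of the divisor, choose local coordinates in which the divisor is $y_1=0$ and its complement maps into $\cN^\circ$. Then
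\[
f^*\vartheta_\cN=y_1^{-k}\sum_jg_j\,dy_j,
\]
with the $g_j$ regular and not all zero at $y$. The restriction of this form to a smooth curve $\Gamma$ through $y$ with general tangent direction has a pole at $y$.

Let $F=K(\Gamma)$ and $\cO=\cO_{\Gamma,y}$. By Tsen's Theorem and Hilbert's Theorem 90, principal $G/K^*$-bundles over $F$ are trivial. So the generic point of $\Gamma$ lifts to some $x\in T(F)$, and the restricted form is $x^*\vartheta$. For $v\neq0$ the pair $(x,v)$ gives an $F$-point of $M$. This extends to an $\cO$-point because $\pi$ is proper, and the extension lifts to $Z$ because principal $G$-bundles over $\cO$ are trivial. Thus $x$ is conjugate under $G(F)$ to a point with entries in $\cO$. By \eqref{e:gauge}, $x^*\vartheta$ is regular at $y$, a contradiction.
\end{proof}

\section{Lowering the dimension vector}
\label{s:lower}

Suppose that $\alpha_i>0$. Adding the one-dimensional representation $S_i$ at vertex $i$, with all arrows zero, gives a restriction map
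\[
r:K[\Rep(\overline Q,\alpha)]^{\GL(\alpha)}\to K[\Rep(\overline Q,\alpha-\epsilon_i)]^{\GL(\alpha-\epsilon_i)} .
\]
It sends each $\sigma_k(w)$ to the function of the same name. Hence it is surjective, and for $\lambda=0$ it maps one ideal $J$ onto the other. We obtain a closed embedding
\begin{equation}\label{e:embed}
\cN_Q(0,\alpha-\epsilon_i)\to\cN_Q(0,\alpha).
\end{equation}
For varieties in characteristic zero, the following result is \cite[Lemma 2.3]{CBde}, where it is attributed to Maffei.

\begin{lemma}\label{l:lower}
If $(\alpha,\epsilon_i)>0$, then \eqref{e:embed} is an isomorphism.
\end{lemma}

\begin{proof}
We must show that $\Ker r\subseteq J$. There is no loop at $i$. Let $V=K^{\alpha_i}$, and let $W$ be the direct sum of the spaces $K^{\alpha_{h(a)}}$ over the arrows $a\in\overline Q$ with tail $i$. Their dimensions $n$ and $m$ satisfy $2n>m$.

Write a point of $X$ as $(A,B,y)$, where $A:V\to W$ and $B:W\to V$ collect the arrows at $i$, and $y\in X'$ collects the rest. Choose signs so that $\mu(x)_i=BA$, and write $G=\GL(V)\times G'$. Every oriented cycle can be rotated to start at a vertex other than $i$. So by Donkin's theorem every invariant has the form $f(AB,y)$, with
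\[
f\in(K[\Endom W]\otimes K[X'])^{G'}.
\]
Suppose that this invariant is in $\Ker r$. Then $f(C,y)=0$ whenever $C$ has rank less than $n$. If $n>m$ this means that $f=0$, so assume that $n\le m$. The ideal $I_n$ generated by the $n\times n$ minors is prime, so $f\in I_n\otimes K[X']$.

For a partition $\nu$ put $\wedge^\nu W=\bigotimes_j\wedge^{\nu_j}W$, and let $L_\nu W$ be its Schur module quotient. By the Cauchy formula \cite[Theorem III.1.4]{ABW}, each homogeneous component of $I_n$ has a finite filtration with factors $L_\nu W\otimes L_\nu W^*$, where $\nu_1\ge n$. Each factor is the image of $\wedge^\nu W\otimes\wedge^\nu W^*$ under the map given by products of minors.

The module $\wedge^\nu W$ is good, and its highest weight occurs once and is that of $L_\nu W$. So the kernel of $\wedge^\nu W\to L_\nu W$ is good \cite[II.4.16]{Jan}, and likewise for $W^*$. These kernels remain good for $G'$, which acts diagonally through a Levi subgroup of $\GL(W)$. It follows that
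\[
(\wedge^\nu W\otimes\wedge^\nu W^*\otimes K[X'])^{G'}\to(L_\nu W\otimes L_\nu W^*\otimes K[X'])^{G'}
\]
is surjective. Working down the filtration, and separating the first minor in each product, we can write
\[
f(C,y)=\sum_{k\ge n}\tr\bigl(\wedge^kC\cdot g_k(C,y)\bigr),
\]
where $g_k$ is a $G'$-equivariant polynomial map to $\Endom(\wedge^kW)$. On putting $C=AB$, only the term $k=n$ survives.

Let $\dagger$ denote the adjoint for the pairing $\wedge^nW\times\wedge^{m-n}W\to\wedge^mW$. Jacobi's formula for complementary minors says that $\wedge^nC=\det C\cdot(\wedge^{m-n}C^{-1})^\dagger$ for invertible $C$. For $z\in\Endom V$, let $\Phi(A,B,z)$ be the coefficient of $t^n$ in the power series
\[
\det(1+tz)\,\bigl(\wedge^{m-n}(1-tA(1+tz)^{-1}B)\bigr)^\dagger .
\]
Jacobi's formula for $C=1+tAB$ shows that $\Phi(A,B,BA)=\wedge^n(AB)$. On the other hand, for $z=0$ the series is a polynomial of degree at most $m-n<n$, so $\Phi(A,B,0)=0$. Thus
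\[
\tr\bigl(\Phi(A,B,z)\,g_n(AB,y)\bigr)
\]
is an invariant function on $X\times\g$ which vanishes for $z=0$ and equals $f(AB,y)$ for $z=\mu(x)_i$. Hence $f(AB,y)\in J$.
\end{proof}

\section{Completion of the proof}
\label{s:completion}

\begin{theorem}\label{t:S}
$\cN$ has property \textup{(S)} for all $Q$, $\lambda$, $\alpha$ and $U$.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:etale} we need only consider $\cN_Q(0,\alpha)$. We use induction on $\sum_i\alpha_i$, the case $\alpha=0$ being trivial. Delete the vertices with $\alpha_i=0$.

If $Q$ is disconnected, then $\cN$ is a product. The direct sum of generic representations is generic and the 2-forms add, so property (S) passes from the factors to $\cN$. If $(\alpha,\epsilon_i)>0$ for some $i$, we apply Lemma~\ref{l:lower}; a generic representation is obtained by adding $S_i$, which does not change the 2-form.

So suppose that $Q$ is connected and that $(\alpha,\epsilon_i)\le0$ for all $i$. Given $\alpha=\beta+\gamma$ with $\beta,\gamma\in\N^I\setminus\{0\}$, put $u_i=\beta_i/\alpha_i$. Expanding both sides verifies the identity, due to Kac \cite{Kac},
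\[
(\beta,\gamma)=\sum_i\alpha_iu_i(1-u_i)(\alpha,\epsilon_i)-\sum_{a\in Q}\alpha_{h(a)}\alpha_{t(a)}(u_{h(a)}-u_{t(a)})^2 .
\]
This is negative unless the $u_i$ are all equal and every $(\alpha,\epsilon_i)$ is zero. In that event $Q$ is extended Dynkin and $\alpha=m\delta$ with $m\ge2$. Apart from this case, then, \eqref{e:neg} holds, and by (B) we can apply Theorem~\ref{t:basic}.

For $\alpha=m\delta$ we add a framing, as in \cite{GG}. Let $Q^+$ be obtained by joining a new vertex $\infty$ by one arrow to a vertex 0 with $\delta_0=1$, and let $\alpha^+=m\delta+\epsilon_\infty$. If $0\neq\gamma\in\N^I$, then
\[
(\alpha^+-\gamma,\gamma)=-\gamma_0-(\gamma,\gamma)<0 ,
\]
so \eqref{e:neg} holds for $\alpha^+$. By Theorem~\ref{t:basic}, the scheme $\cN_{Q^+}(0,\alpha^+)$ has property (S) and is integral of dimension $2p(\alpha^+)=2m$. The same theorem shows that $\cN_Q(0,\delta)$ has dimension 2. The direct sum map $N_Q(0,\delta)^m\to\cN_Q(0,m\delta)$ has finite fibres, so its target has dimension at least $2m$. Hence the closed embedding
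\[
\cN_Q(0,m\delta)\to\cN_{Q^+}(0,\alpha^+)
\]
of \eqref{e:embed} is an isomorphism. A generic representation for $\alpha^+$ therefore has $S_\infty$ as a composition factor over an algebraic closure, and so over its field of definition, as in Lemma~\ref{l:form}. The direct sum of its other composition factors is a generic representation for $m\delta$, with the same 2-form.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:eq}]
By Theorem~\ref{t:S} and Lemma~\ref{l:same} we have $N_Q(\lambda,\alpha)=\cN_Q(\lambda,\alpha)$, which is Theorem~\ref{t:eq}. More generally, any GIT quotient $N$ of $\mu^{-1}(\lambda)_{\mathrm{red}}$ has an open cover by schemes $\cN$, for various $U$. Their 2-forms agree on overlaps by Lemma~\ref{l:form}. Thus $N$ is normal and Gorenstein, with symplectic singularities.

The Pfaffian of the 2-form is a volume form which generates the dualizing sheaf $\cD_N$. If $f:Y\to N$ is proper and birational with $Y$ normal, the pullback of this volume form is regular on the smooth locus of $Y$. So all discrepancies are non-negative, and $f_*\cD_Y=\cD_N$. The first statement says that $N$ is canonical. Since $N$ is Cohen-Macaulay, the second says that it is pseudo-rational \cite[\S4]{LT}.
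\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Z}]
The rings of invariants of $X$ and $X\times\g$ are obtained by base change from $\Z$, because the coordinate rings are good. So $K[\cN_Q(0,\alpha)]=R\otimes_\Z K$, where $R$ is the graded ring defined in the same way over $\Z$. Its graded pieces are finitely generated abelian groups, so it is enough to show that the Hilbert series is independent of $K$.

The reductions in the proof of Theorem~\ref{t:S} preserve the grading and do not depend on $K$, so we may assume the hypotheses of Theorem~\ref{t:basic}. The Hilbert series is then the graded Euler characteristic of $\HH^*(G,\cK_0)$. For a finite-dimensional $G$-module, the Euler characteristic of its cohomology is the coefficient of the trivial character when its character is expanded in Weyl characters. The characters of the terms of $\cK_0$ are independent of $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conj}]
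Let $T$ be the variety of tuples $(M_j)$. Take the star-shaped quiver with one arm for each $C_j$, with $\lambda$ and $\alpha$ as in \cite[\S\S1, 9]{CBno}. Up to sign and the addition of a scalar, the cycle of length 2 from the centre along the $j$th arm defines a matrix $M_j$. By \cite[Theorem 2.1]{CBpar} this gives a surjective map $\mu^{-1}(\lambda)\to T$. Hence $K[T]^{\GL(n,K)}$ embeds in $K[N_Q(\lambda,\alpha)]$.

By Theorem~\ref{t:eq} the latter ring is generated by the $\sigma_k(w)$. The relations along the arms express any cycle based at the centre as a polynomial in the $M_j$, and show that a cycle which avoids the centre has constant characteristic polynomial. So the embedding is an isomorphism, and Theorem~\ref{t:main} applies.
\end{proof}

\begin{remark}
In Theorem~\ref{t:main} one cannot replace `pseudo-rational' by `$F$-rational', nor add `Frobenius split'. The familiar obstruction from rational double points appears here as follows. Take $Q$ of type $\tilde E_8$ and $\alpha=\delta$. By Corollary~\ref{c:Z}, the ring $K[N_Q(0,\delta)]$ has the same Hilbert series as the invariants of the binary icosahedral group, so it vanishes in degrees 1 to 11. Its dualizing module is generated by $\omega_\cN$, which has degree 2. The Cartier operator divides degrees by $\ell$, so it can be surjective only if there is a non-zero function of degree $2\ell-2$. This fails for $\ell=2,3,5$.
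\end{remark}

\begin{remark}\label{r:fibre}
Let $R$ be the coordinate ring of the scheme-theoretic fibre $\mu^{-1}(\lambda)$. The composition $K[\cN]\to R^G\to K[N_Q(\lambda,\alpha)]$ is an isomorphism, so $R^G$ is the direct sum of $K[\cN]$ and its nilradical. The nilradical vanishes if $\ell=0$, by linear reductivity. It also vanishes, for every $\ell$, if the fibre has dimension $\alpha\cdot\alpha-1+2p(\alpha)$, for then $\cK_0$ resolves $R$ and Lemma~\ref{l:small} applies. We do not know whether it always vanishes. For pairs of commuting $n\times n$ matrices and $\ell>n$ it does, by the theorem of Sempliner and Yang \cite{SY} that the fibre itself is normal.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ABW} K. Akin, D. A. Buchsbaum and J. Weyman, Schur functors and Schur complexes, \emph{Adv. Math.} 44 (1982), 207--278.
\bibitem{BR} P. Bardsley and R. W. Richardson, \'Etale slices for algebraic transformation groups in characteristic $p$, \emph{Proc. London Math. Soc.} 51 (1985), 295--317.
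\bibitem{BS} G. Bellamy and T. Schedler, Symplectic resolutions of quiver varieties, \emph{Selecta Math.} 27 (2021); arXiv:1602.00164.
\bibitem{BG} L. Bertsch and S. Gammelgaard, Quiver schemes for nongeneric stability and cornering, arXiv:2505.12156.
\bibitem{BL} R. Bezrukavnikov and I. Losev, Etingof conjecture for quantized quiver varieties, arXiv:1309.1716.
\bibitem{BM} B. Blum-Smith and S. Marques, When are permutation invariants Cohen-Macaulay over all fields?, \emph{Algebra Number Theory} 12 (2018); arXiv:1802.06735.
\bibitem{CBmm} W. Crawley-Boevey, Geometry of the moment map for representations of quivers, \emph{Compositio Math.} 126 (2001), 257--293.
\bibitem{CBde} W. Crawley-Boevey, Decomposition of Marsden-Weinstein reductions for representations of quivers, \emph{Compositio Math.} 130 (2002), 225--239.
\bibitem{CBno} W. Crawley-Boevey, Normality of Marsden-Weinstein reductions for representations of quivers, \emph{Math. Ann.} 325 (2003), 55--79.
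\bibitem{CBpar} W. Crawley-Boevey, Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity, \emph{Publ. Math. IH\'ES} 100 (2004), 171--207.
\bibitem{DZ} M. Domokos and A. N. Zubkov, Semisimple representations of quivers in characteristic $p$, \emph{Algebr. Represent. Theory} 5 (2002), 305--317.
\bibitem{Dconj} S. Donkin, The normality of closures of conjugacy classes of matrices, \emph{Invent. Math.} 101 (1990), 717--736.
\bibitem{Dquiv} S. Donkin, Polynomial invariants of representations of quivers, \emph{Comment. Math. Helv.} 69 (1994), 137--141.
\bibitem{ER} J. Engel and M. Reineke, Smooth models of quiver moduli, \emph{Math. Z.} 262 (2009), 817--848.
\bibitem{GG} W. L. Gan and V. Ginzburg, Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras, \emph{Int. Math. Res. Pap.} (2006), 26439.
\bibitem{HL} D. Halpern-Leistner, The derived category of a GIT quotient, \emph{J. Amer. Math. Soc.} 28 (2015), 871--912.
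\bibitem{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{Kac} V. G. Kac, Infinite root systems, representations of graphs and invariant theory, \emph{Invent. Math.} 56 (1980), 57--92.
\bibitem{King} A. D. King, Moduli of representations of finite dimensional algebras, \emph{Quart. J. Math. Oxford} 45 (1994), 515--530.
\bibitem{KP} H. Kraft and C. Procesi, Closures of conjugacy classes of matrices are normal, \emph{Invent. Math.} 53 (1979), 227--247.
\bibitem{LT} J. Lipman and B. Teissier, Pseudo-rational local rings and a theorem of Brian\c con-Skoda about integral closures of ideals, \emph{Michigan Math. J.} 28 (1981), 97--116.
\bibitem{MK} V. B. Mehta and W. van der Kallen, A simultaneous Frobenius splitting for closures of conjugacy classes of nilpotent matrices, \emph{Compositio Math.} 84 (1992), 211--221.
\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.
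\bibitem{SY} J. Sempliner and X. Yang, On the normality of the commuting scheme, arXiv:2609.27360.
\bibitem{Tel} C. Teleman, The quantization conjecture revisited, \emph{Ann. of Math.} 152 (2000), 1--43.
\bibitem{Vac} F. Vaccarino, Linear representations, symmetric products and the commuting scheme, \emph{J. Algebra} 317 (2007), 634--641.
\bibitem{VdB} M. Van den Bergh, Cohen-Macaulayness of modules of covariants, \emph{Invent. Math.} 106 (1991), 389--409.
\bibitem{Zhou} Y. Zhou, On the reducedness of quiver schemes, arXiv:2201.09838.
\end{thebibliography}

\end{document}
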